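\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem*{mainlemma}{Main Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{main}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\mbar}{{\overline{\mathcal M}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bd}{\mathbf{d}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}

\title[Tautological equations and integrability]
{Integrable hierarchies, 3-spin relations, and the equivalence of
tautological equations with integrability}
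\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two results on the dispersionless KdV hierarchy.
\begin{enumerate}
\item Its integrable Hamiltonian deformations, \emph{with no assumption on the
dispersion}, correspond bijectively to the potentials satisfying the string
equation, the dilaton equation and the 3-spin tautological equations of compact
type.
\item Its deformation cohomology is computed by finite complexes with one term
for each singularity $A_{r-1}$. The first differential is given by the
Faber--Zagier relations.
\end{enumerate}
The first result comes from the invariance of the tautological equations under
a nonlinear group of canonical transformations.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

\subsection{Moduli of curves and integrable hierarchies}

By the Witten--Kontsevich theorem, the intersection numbers of cotangent
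classes on $\mbar_{g,n}$ are governed by the KdV hierarchy. Y.-P.~Lee
\cite{Lee} approached two generalizations, Witten's $r$-spin conjecture and the
semisimple Virasoro conjecture, through tautological equations. He proved both
up to genus two by showing that these equations are invariant under Givental's
group. Faber--Shadrin--Zvonkine \cite{FSZ} and Teleman \cite{Te} later settled
all genera, and a proof of the Virasoro conjecture for all targets has been
announced in \cite{LW}. Buryak \cite{Bu} attached an integrable hierarchy to
every cohomological field theory, using double ramification cycles.

These results lead from geometry to integrability. They leave open how much of
the geometry is remembered by integrability alone.

\subsection{Tautological equations}

The Faber--Zagier relations among $\kappa$ classes on $\mathcal M_g$ were
proved in \cite{PP}. Pixton extended them to $\mbar_{g,n}$, and
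Pandharipande--Pixton--Zvonkine \cite{PPZ} proved the extended relations by
observing that Givental's formula for Witten's 3-spin class can have no pole on
the discriminant. The Faber--Zagier relations are conjectured to be complete.
This holds for $g\le 23$ by Faber's computations (see \cite{PP}), and for
$g=25$ by \cite{Pi}.

\subsection{Dubrovin's classification problem}

The Hamiltonians $\int h(v)\,dx$ commute for the Poisson operator $\p_x$. They
generate the dispersionless KdV, or Hopf, hierarchy $v_t=h''(v)v_x$. Dubrovin
\cite{Du} asked for all deformations of this commuting family, and found them
up to order four. Computations in higher order led to universality conjectures
\cite{DLYZ, YZ}, which describe the deformations with nonzero KdV term by means
of Hodge integrals. See \cite{BR} for recent progress. We treat the problem
without any nondegeneracy assumption.

\subsection{Main results}

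The terms used below are defined in Sections~\ref{s:1} and~\ref{s:2}.

\begin{main}
There is a bijection between
\begin{enumerate}
\item[(i)] integrable Hamiltonian deformations of the Hopf hierarchy, up to
canonical transformations, and
\item[(ii)] potentials $F=F_0+\sum_{g\ge1}\ep^{2g}F_g$ satisfying the string,
dilaton and 3-spin equations, up to adding a constant multiple of $\ep^2$.
\end{enumerate}
Moreover, every integrable deformation is equivalent to one which is even in
$\ep$.
\end{main}

Item (i) makes no reference to curves. The theorem says that commutativity of
the flows forces the 3-spin equations, and forces nothing else.

For the linearized problem we can compute all obstruction groups. The
deformation complex with constant coefficients splits into summands
$\Lambda_{g,d}$, where $2g$ is the order of the deformation and $d\in g+\zz$
records its degree in $v$ (Section~\ref{s:6}).

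\begin{theorem} \label{t:lin}
Let $g\in\frac12\zz$ and $g>1$. The cohomology of $\Lambda_{g,d}$ is that of a
finite complex $C^1\to C^2\to\cdots$. The space $C^{r-1}$ has a basis indexed
by the pairs of partitions $(\mu,\nu)$ such that no part of $\mu$ is congruent
to $-1$ modulo $r$, all parts of $\nu$ lie in $\{2,\dots,r-1\}$, and
\begin{equation} \label{e:size}
 |\mu|+|\nu|=rd-(r-2)(g-1)-\tfrac12(r-2)(r+1).
\end{equation}
For integral $g$, the space $C^1$ is dual to
$\cc[\kappa_1,\kappa_2,\dots]_d$, and the transpose of $C^1\to C^2$ sends the
basis to nonzero multiples of the Faber--Zagier relations of genus $g$ and
degree $d$. In particular $H^1(\Lambda_{g,d})$ is dual to the Faber--Zagier
quotient in degree $d$.
\end{theorem}

Here is the idea of the proof of the Main Theorem. Canonical transformations
with poles along $v_x=0$ act on a space of extended potentials by
Hamilton--Jacobi equations. They preserve the tautological equations and are
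transitive on the solutions. The stabilizer of $F_0$ consists of the
transformations without poles. Both (i) and (ii) then describe the points of
this homogeneous space which are fixed by the Hopf flows.

\begin{remark*}
1. The strategy of proving invariance under a group is that of \cite{Lee}, and
the Lagrangian language is Givental's \cite{Gi}. The passage between
$R$-matrices and forms on a spectral curve is the dictionary of \cite{DOSS}.
The principle that regularity need only be tested at $A_2$ singularities
appears in the work of Milanov \cite{Mi} and Janda \cite{Ja}.

2. We do not prove that the Faber--Zagier relations are complete. By
Theorem~\ref{t:lin}, completeness in genus $g$ is equivalent to the statement
that the first order deformations of order $2g$ with constant coefficients
form a space of dimension $\dim R^*(\mathcal M_g)$.
\end{remark*}

\section{Review of Hamiltonian deformations} \label{s:1}

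We fix the following notation.
\begin{enumerate}
\item[(i)] $\OO$ is $\cc[v]$, $\cc[[v]]$, or the ring of holomorphic functions
on a disc.
\item[(ii)] $P=\OO[v_1,v_2,\dots]$ and $M_1=P[v_1^{-1}]$. The variable $v_k$ has
\emph{order} $k$, and $\p=\sum_{k\ge0}v_{k+1}\,\p/\p v_k$, where $v_0=v$.
\item[(iii)] $\fp=P/\p P$ and $\fq=M_1/\p M_1$. These are Lie algebras under
\[
 \{H,K\}=\int E(H)\,\p E(K)\,dx,\qquad
 E=\sum_{k\ge0}(-\p)^k\frac{\p}{\p v_k}.
\]
\item[(iv)] $G_\fp$ and $G_\fq$ are the pro-unipotent groups with Lie algebras
$\prod_{m\ge2}\ep^m\fp_{m-1}$ and $\prod_{m\ge2}\ep^m\fq_{m-1}$. The subscript
is the order.
\end{enumerate}

\begin{definition*}
An \emph{integrable deformation} is a family of pairwise commuting elements of
$\fp[[\ep]]$ of the form
\begin{equation} \label{e:def}
 H_h=\int h(v)\,dx+\sum_{m\ge2}\ep^m\int\sum_{i\ge3}h^{(i)}(v)\,k_{m,i}\,dx,
 \qquad h\in\OO.
\end{equation}
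The inner sums are finite, and $k_{m,i}\in P$ has order $m$. Two deformations
are \emph{equivalent} if they are conjugate under the group $G_\fp$ of
canonical transformations.
\end{definition*}

The condition $i\ge3$ says that mass and momentum are not deformed. There is no
term with $m=1$ because $\fp_1=0$. We write $\int h$ for $\int h(v)\,dx$. Since
$E(H)v_1$ is a total derivative, $\{H,\int h\}=\int h''E(H)v_1\,dx$ can be
written using only $h'''$. So conjugation preserves the shape \eqref{e:def}.
The same holds for $G_\fq$ if we allow $k_{m,i}\in M_1$.

\subsection{Quasi-triviality}

Results of the following kind are known, see \cite{LZ, Du}. We prove the version
we need.

\begin{lemma} \label{l:qt}
Every integrable deformation has the form $H_h=Q(\int h)$ with $Q\in G_\fq$.
The element $Q$ is unique up to a central factor $\exp(\ep^2Z)$ with $E(Z)=0$.
\end{lemma}

\begin{proof}
Regard $x$ as a function of $v$. Put $D=v_1^{-1}\p$ and
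$X_k=D^{k-1}(v_1^{-1})$, so that $M_1=\OO[X_1^{\pm1},X_2,\dots]$. A functional
of order $n$ is $H=\int\phi\,dv$, with $\phi$ of degree $1-n$ in the $X_k$. Its
variational derivative $\mathsf E(H)=\sum_{k\ge1}(-D)^k\p\phi/\p X_k$ equals
$-E(H)$. Hence $\{H,\int h\}=-\int h''\,\mathsf E(H)\,dv$. We use the following
fact.

($*$) \emph{If $\phi$ is homogeneous of nonzero degree and $\int f\phi\,dv=0$
for all polynomials $f(v)$, then $\phi=0$.}

Indeed, let $X_k$ be the last variable occurring in $\phi$. The coefficient of
$f^{(k)}$ in $\mathsf E(\int f\phi\,dv)$ is $\pm\p\phi/\p X_k$.

Suppose that after a conjugation $H_h=\int h+\ep^mK_h+O(\ep^{m+1})$.
Integration by parts gives $K_h=\int h''k\,dv$, where $k=Dl$ has degree $1-m$.
Let $L=\sum_j(\p k/\p X_j)D^j$. Commutativity in order $\ep^m$ says that
$\int f\,L\tilde f\,dv=\int\tilde f\,Lf\,dv$ for all $f,\tilde f$. By ($*$) the
operator $L$ is self-adjoint. It suffices to find $H\in\fq_{m-1}$ with
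$\mathsf E(H)=k$, since $\exp(\ep^mH)$ then removes $K_h$.

For $m>2$, adjoin $X$ with $DX=X_1$. The functional
$\int Xk\,dv=-\int X_1l\,dv$ has variational derivative $k+L^*X=(2-m)k$. Divide
it by $2-m$.

For $m=2$ the density is still polynomial. So $K_h=\int(Jh'')X_1^{-1}dv$ for a
differential operator $J$ over $\OO$ with $J1=0$. Then $L=-J^*X_1^{-2}D$ and
$L^*=DX_1^{-2}J$. If $J$ had order $n\ge2$, then $X_{n+1}$ would occur in $L$
and not in $L^*$. Hence $J=c'(v)D$ with $c\in\OO$, and
$H=-\int c\,X_2X_1^{-1}dv$ works.

For uniqueness, let $Q$ fix every $\int h$, and let $\ep^mH$ be the lowest term
of $\log Q$. By ($*$) we have $\mathsf E(H)=0$. If $m=2$, this is the permitted
central factor. If $m>2$, Euler's identity gives $(2-m)H=\int X_1\gamma\,dv$,
where $D\gamma=-\mathsf E(H)=0$ and $\gamma$ has degree $1-m$. So $\gamma=0$
and $H=0$.
\end{proof}

\section{Axiomatic potentials} \label{s:2}

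\subsection{The equations}

From now on the argument of a function in $\OO$ may also be called $u$.

\begin{definition*}
A \emph{potential} is a series $F=\sum_{g\ge0}\ep^{2g}F_g$ with
$F_g\in\OO[y_1^{\pm1},y_2,\dots][[y_0]]$ and $F_0|_{y_0=0}=0$, which satisfies
the \emph{dilaton} and \emph{string equations}
\[
 \sum_k y_k\frac{\p F_g}{\p y_k}=(2-2g)F_g,\qquad
 \frac{\p F}{\p u}+\frac{y_0^2}2+\sum_k y_{k+1}\frac{\p F}{\p y_k}=0.
\]
\end{definition*}

Since $y_1$ is invertible, the string equation determines $F$ from its
restriction to $y_0=0$. In particular $F_0=-y_0^3/6y_1+\cdots$ is the genus zero
potential of a point, with dilaton shift $y_k=t_k-\delta_{k1}$. Let $\LL_F(u)$
be the graph of $dF$ in Givental's space. Its points are the series
\[
 \sum_{k\ge0}y_kz^k+\sum_{k\ge0}\frac{\p F}{\p y_k}(-z)^{-k-1}.
\]

Introduce the Faber--Zagier series
\[
 A(T)=\sum_{k\ge0}\frac{(6k)!}{(3k)!(2k)!}T^k,\qquad
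 B(T)=\sum_{k\ge0}\frac{(6k)!}{(3k)!(2k)!}\frac{6k+1}{6k-1}T^k
\]
and the two row vectors
\[
 \Gamma_\pm(z)=(\pm6a)^{-1/2}\big(A(\pm T),\ \mp aB(\pm T)\big),
 \qquad T=\frac{z}{1728a^3}.
\]
Let $R=\OO[p_0^{\pm1},p_1,p_2,\dots][[a]]$, let $b=(b_0,b_1)$ be formal
variables, and let $\zeta_+$ be the column vector
\begin{equation} \label{e:zeta}
 \zeta_+=\Big(b_0+\sum_{i\ge0}p_{3i}z^{i+1},\ \
 b_1+\sum_{i\ge0}p_{3i+1}z^{i+1}\Big)^t.
\end{equation}
There is a unique $\zeta_-=\sum_{k\ge1}\zeta_{-k}z^{-k}$, with coefficients in
the ideal $(b,\ep)$ of $R[a^{-1}][[b,\ep]]$, such that for both signs
\begin{equation} \label{e:glue}
 \Gamma_\pm\cdot(\zeta_++\zeta_-)\in\LL_F(u\mp2a^3).
\end{equation}
It is found by iteration, because the rows $\Gamma_\pm(0)$ are independent and
the derivatives of $F$ lie in $(y_0^2,\ep^2)$. It does not depend on the square
roots, because $F$ is even in $y$.

\begin{definition*}
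$F$ satisfies the \emph{3-spin equations} if $\zeta_-$ contains no negative
powers of $a$.
\end{definition*}

\begin{remark*}
The following explains the name, and is not used in the proofs. The matrix with
rows $\Gamma_\pm$ is, up to normalization, the inverse $R$-matrix of
\cite{PPZ}. Solving \eqref{e:glue} by iteration gives the tree part of
Givental's graph sum. Its polar coefficients are thus the 3-spin relations on
curves of compact type, with vertex integrals replaced by derivatives of $F$.
For example, suppose that $F_1=cu$ and $F_2=-c'y_2y_1^{-3}$ at $y_0=0$. The
equation in order $\ep^4$ is $c'=\frac7{10}c^2$. This is a part of Mumford's
genus two equation, and it is satisfied by $c=\int\lambda_1=\frac1{24}$ and
$c'=\int\lambda_2\psi^2=\frac7{5760}$.
\end{remark*}

\subsection{Laplace transforms}

Near a simple critical point write a function as $W=u+t^2/2$. The Laplace
transform $\sigma^\wedge$ of a Laurent form $\sigma$ is the formal expansion of
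$(2\pi z)^{-1/2}\int e^{-t^2/2z}\sigma$. Explicitly,
$(t^{2k}dt)^\wedge=(2k-1)!!\,z^k$ and $(t^{2k+1}dt)^\wedge=0$ for all
$k\in\zz$. It satisfies
\begin{equation} \label{e:parts}
 (f\,dW)^\wedge=z\,(df)^\wedge.
\end{equation}

For $W=w^r+s_2w^{r-2}+\dots+s_{r-1}w+u$, define the forms
\[
 \omega_j=w^jdw\quad(0\le j\le r-2),\qquad\omega_{r-1}=dW,\qquad
 \omega_{j+r}=\Big(\int_0^w\omega_j\Big)dW.
\]
The form $\omega_j$ is homogeneous if $\deg w=1$ and $\deg s_k=k$. Modulo the
$s_k$ it is a nonzero multiple of $w^jdw$. So the $\omega_j$ are a topological
basis of the power series forms over any ring complete in the $s_k$.

Take $W=w^3+sw+u$ with $s=-3a^2$. Its critical points are $\pm a$, and its
critical values are $u\mp2a^3$. We have $W-W(a)=3a(w-a)^2+(w-a)^3$. Expanding
the exponential of the cubic term and taking Gaussian moments gives
\[
 \big((dw)^\wedge_\pm,\ (w\,dw)^\wedge_\pm\big)=\Gamma_\pm.
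\]
Define $X_+(w)$ by $X_+(0)=0$ and $dX_+=\sum p_j\omega_j$, and put
\begin{equation} \label{e:sigma}
 \sigma_+=(b_0+b_1w)\,dw+X_+\,dW.
\end{equation}
By \eqref{e:parts}, the transforms of $\sigma_+$ at $\pm a$ are
$\Gamma_\pm\zeta_+$.

\begin{lemma} \label{l:g0}
$F_0$ satisfies the 3-spin equations.
\end{lemma}

\begin{proof}
This is the genus zero case of Givental's formula, and we recall the argument.
The graph $\LL_{F_0}$ does not depend on $u$. It contains the power series with
$y_0=0$, and by the string equation it is invariant under $e^{c/z}$ for formal
$c$ \cite{Gi}.

For formal $\beta=(\beta_0,\beta_1)$ consider
$z\,(e^{-(\beta_0+\beta_1w)/z}dX_+)^\wedge_\pm$. Expand it at the critical point
of $W+\beta_0+\beta_1w$ instead. It becomes $e^{c_\pm/z}$ times a power series
divisible by $z$, with $c_\pm\in(\beta)$. So it lies on $\LL_{F_0}$.

On the other hand, by \eqref{e:parts} the transform of $w^jdw$ is $\Gamma_\pm$
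times a vector of polynomials in $z$ and $s$. So the same series is
$\Gamma_\pm\zeta$, where $\zeta$ has coefficients in $R[[\beta]]$. Write the
nonnegative part of $\zeta$ in the form \eqref{e:zeta}, with parameters $b'$
and $p'$. Then $p'_j=p_j+O(\beta)$, and to first order in $\beta$
\[
 b_0'+b_1'w\equiv-(\beta_0+\beta_1w)(p_0+p_1w)\pmod{W'}.
\]
Thus $(\beta,p)\mapsto(b',p')$ is invertible without inverting $a$. The negative
part of $\zeta$, as a function of $(b',p')$, has no pole.
\end{proof}

\section{Residues at critical points} \label{s:3}

\subsection{The Cousin complex}

For $r\ge2$ let $M_r$ be the top local cohomology of $P[v_r^{-1}]$ along the
ideal $I=(v_1,\dots,v_{r-1})$. It has an $\OO$-basis of monomials in which
$v_1,\dots,v_{r-1}$ have negative exponents, $v_r$ has any exponent, and the
other exponents are nonnegative. The sequence
\begin{equation} \label{e:cousin}
 0\to P\to M_1\to M_2\to M_3\to\cdots
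\end{equation}
is exact, as one sees on monomials. Derivations of $P$ act on it.

Adjoin to $P[v_r^{-1}]$ an $r$-th root $\rho$ of $v_r/r!$, and let $S_r$ be the
$I$-adic completion. Then $M_r$ is the $\zz/r$-invariant part of
$\widetilde M_r=H^{r-1}_I(S_r)$.

\begin{lemma} \label{l:nf}
There are unique $s_2,\dots,s_{r-1},w_0\in I$ and $X\in S_r[[w]]$ with
$X(w_0)=0$ and $X'(w_0)\equiv\rho^{-1}\pmod I$, such that
\[
 \sum_{k\ge1}\frac{v_k}{k!}X(w)^k=W(w)-W(w_0).
\]
Define $u$ and the $p_j$ by $v=W(w_0)$ and $dX=\sum p_j\omega_j$. Then
\[
 S_r=\OO[p_0^{\pm1},p_1,\dots][[s_2,\dots,s_{r-1},w_0]],\qquad
 \p=\frac1{X'(w_0)}\frac{\p}{\p w_0},
\]
where $\OO$ now consists of functions of $u$.
\end{lemma}

\begin{proof}
In the variable $t=w-w_0$, the right side is an arbitrary polynomial
$t^r+\sum_{0<i<r}a_it^i$ with $a_i\in I$. Modulo $I$ we find $X$ by taking an
$r$-th root. Let $\mathfrak a=I^n/I^{n+1}$. The linearized equation is the map
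\[
 t\,\mathfrak a[[t]]\oplus\mathfrak a^{r-1}\to t\,\mathfrak a[[t]],\qquad
 (\delta X,\delta a)\mapsto\frac{rt^{r-1}\delta X}{X'}-\sum_i\delta a_i\,t^i,
\]
which is bijective. This gives existence and uniqueness, over any complete
ring. Conversely $W$, $w_0$ and $dX$ determine the $v_k$ and $\rho$, so they are
coordinates. The derivation $\p$ moves the base point on the $x$-line. By
uniqueness this leaves $W$ and $dX$ fixed, and moves $w_0$ with speed
$1/X'(w_0)$.
\end{proof}

Local cohomology, with its action of derivations, does not depend on the
generators of $I$. So $\widetilde M_r$ is also free over
$\OO[p_0^{\pm1},p_1,\dots]$ on the monomials with negative exponents in all of
$s_2,\dots,s_{r-1},w_0$. It follows that \emph{$\p$ is injective on $M_r$}, and
that its cokernel $\overline M_r$ is described by the map
\begin{equation} \label{e:res}
 \phi\mapsto\Res_{w_0=0}\ \phi\,X'(w_0)\,dw_0.
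\end{equation}
For $r=2$ we get $\overline M_2=\OO[v_2^{\pm1},v_3,\dots]$, the ring of functions
of the jet of $v(x)$ at a simple critical point. The map \eqref{e:res} is then
the residue of $\phi\,dx$ at that point. We write it as $\Res\phi$.

\subsection{Which functions are residues}

For $\Theta\in\overline M_2$, let $\Theta^\pm\in R[a^{-1}]$ be its values at the
two critical points of the function $v(x)$ given by $v=w^3-3a^2w+u$ and
$x=X_+(w)$.

\begin{lemma} \label{l:res}
\emph{(a)} The map $\fp\to\fq$ is injective, and $\Res$ identifies $\fq/\fp$ with
the space of $\Theta\in\overline M_2$ for which $\Theta^++\Theta^-\in R$.

\emph{(b)} Let $K_h=\int\sum_{i\ge3}h^{(i)}k_i\,dx$ with $k_i\in M_1$. If
$\Res K_h=0$ for all $h$, then the $k_i$ can be chosen in $P$.
\end{lemma}

\begin{proof}
(a) Split \eqref{e:cousin} into short exact sequences. Since $\p$ is injective
on every $M_r$ with $r\ge2$, the snake lemma gives an exact sequence
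\[
 0\to\fp\to\fq\to\overline M_2\to\overline M_3.
\]
We claim that the last map sends $\Theta$ to the polar part of
$\Theta^++\Theta^-$ in $s$, up to sign.

Put $\tau=3w_0^2+s$, and use $\tau,w_0$ as generators of $I$ in $S_3$. The
element $v_1$ is a unit times $\tau$. Modulo $\tau$, the element $v_2$ is a unit
times $w_0$. So for $\phi\in M_2$ the product $\phi X'(w_0)$ is represented by a
series of terms $w_0^i\tau^{-j}$, with coefficients in
$\OO[p_0^{\pm1},p_1,\dots]$. Here $j\ge1$ is bounded and $i$ is bounded below.
If $\Theta=\Res\phi$, then $\Theta^++\Theta^-$ is the sum of the residues of this
series at the two zeros of $\tau$, taken in $w_0$ with $s$ fixed.

For $i\ge0$ the sum of the two residues of $w_0^i\tau^{-j}dw_0$ is a polynomial
in $s$, and the term vanishes in $\widetilde M_3$. For $i<0$ there is no residue
at infinity, so the sum is minus the residue at $w_0=0$. This residue is found
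by expanding $\tau^{-j}$ in powers of $w_0^2/s$. The same expansion rewrites the
term in the monomial basis of $\widetilde M_3$. The claim follows.

(b) Let $\theta_i$ be a symbol for $h^{(i+2)}(v)$, so that
$\p\theta_i=v_1\theta_{i+1}$. On $\bigoplus_{i\ge1}\widetilde M_r\theta_i$ the
substitution
\begin{equation} \label{e:eta}
 \eta_i=\sum_{k\ge0}\theta_{i+k}\frac{(u-v)^k}{k!}
\end{equation}
is well defined and invertible, because $u-v\in I$. We have $\p\eta_i=0$, and
$\eta_i$ stands for $h^{(i+2)}(u)$. So $\p$ is again injective, with cokernel
$\bigoplus\overline M_2\eta_i$ for $r=2$. The hypothesis says that the class of
$K$ in this cokernel vanishes. The snake lemma applies as in (a).
\end{proof}

\section{The action of canonical transformations} \label{s:4}

\subsection{Extended potentials}

The group $G_\fq$ will act on a space with twice as many variables. Let
$\FF=\OO[q_3^{\pm1},q_4,q_5,\dots][[q_1]]$. Its elements are functions of $u$
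and of a form $\sum_{k\ge1}q_kt^{k-1}dt$, which do not depend on $q_2$. For
$\Theta\in\FF$ put
\[
 \nabla\Theta=\sum_{k\ge1}k\frac{\p\Theta}{\p q_k}t^{-k-1}dt.
\]
If $\alpha$ is a power series in $t$, the derivative of $\Theta$ in the
direction $d\alpha$ is $\p_\alpha\Theta=\Res\alpha\nabla\Theta$. We identify
$y_k=(2k-1)!!\,q_{2k+1}$. For $F\in F_0+\ep\FF[[\ep]]$ set
\[
 W=u+t^2/2,\qquad\sigma_F=\sum_{k\ge1}q_kt^{k-1}dt+\nabla F,\qquad
 X=\sigma_F/dW.
\]

\begin{definition*}
An \emph{extended potential} is a series $F=F_0+\sum_{m\ge2}\ep^mF^{(m)}$ with
the following properties. The coefficient $F^{(m)}\in\FF$ is homogeneous of
degree $2-m$ and invariant under $q_k\mapsto(-1)^kq_k$, and
\begin{equation} \label{e:string}
 \frac{\p F}{\p u}+\frac12\Res X\sigma_F
 =\frac{\p F}{\p u}+\frac{q_1^2}2+\sum_{k\ge1}k\,q_{k+2}\frac{\p F}{\p q_k}=0.
\end{equation}
\end{definition*}

The potentials are exactly the extended potentials which do not depend on the
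$q_k$ with $k$ even. For these, $\sigma_F^\wedge$ is the general point of
$\LL_F(u)$.

We now extend the 3-spin equations. Take $W=w^3-3a^2w+u$ and
$\EE=R[[w]][1/W']$. By Weierstrass division, each element of $\EE$ or
$\EE[a^{-1}]$ is uniquely the sum of a power series, its \emph{regular part},
and of finitely many terms $(c+c'w)/(W')^k$ with $k\ge1$. It has Laurent
expansions in the local coordinates $t$ at $\pm a$.

Let $F$ be an extended potential. There is a unique form
$\sigma=\sigma_++\sigma_-$ in $\EE[a^{-1}][[b,\ep]]\,dw$ such that
\begin{itemize}
\item its regular part is the form $\sigma_+$ of \eqref{e:sigma}, and
$\sigma_-\equiv0$ modulo $(b,\ep)$;
\item its expansion at $\pm a$ is a value of $\sigma_F$, with $u$ replaced by
$u\mp2a^3$.
\end{itemize}
Indeed, the second condition prescribes the two polar parts of $\sigma$ in terms
of the nonpolar parts of its expansions. It is solved by iteration, since
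$\nabla F\in(q_1^2,\ep^2)$. We call $\sigma$ the \emph{glued form} of $F$. We say
that $F$ satisfies the 3-spin equations if $\sigma\in\EE[[b,\ep]]\,dw$.

\begin{lemma} \label{l:same}
For a potential, the two definitions of the 3-spin equations agree.
\end{lemma}

\begin{proof}
For $i=0,1$ put $\xi_{i,0}=w^idw$ and $\xi_{i,k+1}=d(\xi_{i,k}/dW)$. For
$k\ge1$ the form $\xi_{i,k}$ has zero regular part. Its polar parts involve only
the $t^{-2j}dt$, and the leading term at $\pm a$ is proportional to
$(\pm a)^it^{-2k}dt$. Since $F$ is a potential, $\nabla F$ also involves only
the $t^{-2j}dt$. Hence $\sigma_-=\sum_{k\ge1}\zeta^i_{-k}\xi_{i,k}$ for suitable
coefficients.

By \eqref{e:parts} the transforms of $\sigma$ are
$\Gamma_\pm(\zeta_++\sum\zeta_{-k}z^{-k})$. So these coefficients solve
\eqref{e:glue}. The $\xi_{i,k}$ lie in $\EE\,dw$. At $a=0$ they become nonzero
multiples of the independent forms $w^{i-3k}dw$. Therefore $\sigma_-$ has a pole
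in $a$ exactly when $\zeta_-$ has one.
\end{proof}

\subsection{Hamilton--Jacobi vector fields}

Return to $W=u+t^2/2$. Modulo $(q_1,\ep)$, the series $dX/dt$ is a power series
with constant term $q_3$. So we can evaluate a density in $M_1$ by substituting
$v_k=(d/dX)^kW$. For $H\in\fq$ define
\[
 \hat H(F)=\Res H\,dX\in\FF[[\ep]].
\]
We view $\hat H$ as a vector field on $F_0+\ep\FF[[\ep]]$.

Let $e$ be the value of $E(H)$. A variation $\delta\sigma$ of $\sigma_F$ at fixed
$W$ changes $v$ at fixed $x$ by $-v_1\delta X$. Hence
\begin{equation} \label{e:var}
 \delta\Res H\,dX=-\Res e\,v_1\delta X\,dX=-\Res e\,\delta\sigma.
\end{equation}
Write $e=e_++e_-$, where $e_-$ is the polar part. For a power series $\alpha$,
define the polar series $N\alpha$ by $d(N\alpha)=\nabla\p_\alpha F$. Then
$\Res\beta\,dN\alpha=\p_\alpha\p_\beta F$ is symmetric in $\alpha$ and $\beta$.
By \eqref{e:var},
\[
 \p_\alpha\hat H(F)=-\Res e\,d(\alpha+N\alpha)=\Res\alpha\,d(e_--Ne_+).
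\]
In other words,
\begin{equation} \label{e:grad}
 \nabla\hat H(F)=d(e_--Ne_+).
\end{equation}

\begin{lemma} \label{l:act}
We have $[\hat H,\hat K]=\{H,K\}\hat{\ }$. Moreover $\hat H$ commutes with the
vector field given by the left side of \eqref{e:string}.
\end{lemma}

\begin{proof}
Let $e'$ be the value of $E(K)$. By \eqref{e:var} and \eqref{e:grad}, the
derivative of $\hat K$ along $\hat H$ is $-\Res e'_+\,d(e_--Ne_+)$. In the
commutator the terms with $N$ cancel. What remains is
\[
 \Res(e_-\,de'_++e_+\,de'_-)=\Res e\,de'=\{H,K\}\hat{\ }(F).
\]
The vector field $V(F)=\frac12\Res X\sigma_F$ satisfies \eqref{e:var} with $-X$
in place of $e$. So the same computation gives
$[\hat H,V]=-\Res e\,dX=-(\p H/\p v)\hat{\ }$. For $U(F)=\p F/\p u$ the chain
rule gives $[\hat H,U]=(\p H/\p v)\hat{\ }$. Hence $[\hat H,U+V]=0$.
\end{proof}

For $H$ in the Lie algebra of $G_\fq$, the flow of $\hat H$ is defined order by
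order in $\ep$, and is polynomial in time at each order. It preserves
homogeneity and the symmetry $t\mapsto-t$. By Lemma~\ref{l:act} it also
preserves \eqref{e:string}. We obtain a right action $F\mapsto F\cdot Q$ of
$G_\fq$ on extended potentials. The time one flow of $\hat H$ pulls $\hat K$
back to $(e^{\ad H}K)\hat{\ }$. Therefore
\begin{equation} \label{e:conj}
 \hat K(F\cdot Q)=0\iff(QK)\hat{\ }(F)=0.
\end{equation}

\begin{lemma} \label{l:stab}
\emph{(a)} $\hat K(F_0)$ is the unique solution of the linearization of
\eqref{e:string} which restricts to $\Res K$ at $q_1=0$.

\emph{(b)} The stabilizer of $F_0$ in $G_\fq$ is $G_\fp$.

\emph{(c)} An extended potential $F$ is a potential if and only if
$(\int h)\hat{\ }(F)=0$ for all $h$.
\end{lemma}

\begin{proof}
(a) It is a solution by Lemma~\ref{l:act}. At $q_1=0$ we have $\nabla F_0=0$, so
$X=q_2+q_3t+\cdots$ is a coordinate and $W$ is a general function of $X$ with a
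simple critical point. This identifies the invariant part of $\FF/(q_1)$ with
$\overline M_2$, and the restriction of $\hat K(F_0)$ with $\Res K$. Uniqueness
holds because $q_3$ is invertible.

(b) By (a) and Lemma~\ref{l:res}(a), $\hat K(F_0)=0$ exactly when $K\in\fp$.
Now argue order by order in $\ep$.

(c) We have
\[
 \Res h(W)\,dX=-\Res h'(W)\,\sigma_F
 =-\sum_{k\ge1}\frac{2k\,h^{(k+1)}(u)}{2^kk!}\frac{\p F}{\p q_{2k}}.
 \qedhere
\]
\end{proof}

\section{Invariance of the 3-spin equations} \label{s:5}

\subsection{Invariance}

\begin{theorem} \label{t:inv} \emph{(Invariance theorem)}
The group $G_\fq$ preserves the set of extended potentials which satisfy the
3-spin equations.
\end{theorem}

\begin{proof}
Let $F$ move along the flow of $\hat H$, and let $\sigma$ be its glued form.
Evaluate $E(H)$ at $v=W$ and $x=\sigma/dW$. The result $e$ lies in
$\ep^2\EE[a^{-1}][[b,\ep]]$, and its expansions at $\pm a$ are the series called
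$e$ in Section~\ref{s:4}. Let $e_{\mathrm{reg}}$ be its regular part.

Call a form \emph{tangent} if its expansion at each of $\pm a$ is
$d(\alpha+N\alpha)$ for some power series $\alpha$. A tangent form with zero
regular part vanishes, because $N\equiv0$ modulo $(b,\ep)$.

For a power series $\alpha$ in $w$, let $\p_\alpha\sigma$ be the derivative of
$\sigma$ when $\sigma_+$ moves in the direction $d\alpha$. Adding a constant
multiple of $dW$ to $\sigma_+$ changes only the two values of $q_2$, and leaves
$\sigma_-$ fixed. So $\p_\alpha$ acts on $\sigma_-$ by a combination of the
$\p/\p b_i$ and $\p/\p p_j$, whose coefficients have no pole in $a$ if $\alpha$
has none. The form $\p_\alpha\sigma$ is tangent, with regular part $d\alpha$.

Differentiate the defining conditions of $\sigma$ in time. By \eqref{e:grad},
the form $\dot\sigma-de$ is tangent. Its regular part is $-de_{\mathrm{reg}}$,
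since $\sigma_+$ does not move. Hence
\[
 \dot\sigma=de-\p_{e_{\mathrm{reg}}}\sigma.
\]
To compute the right side from $\sigma$ we divide only by $W'$ and by
$d(\sigma/dW)/dw$. The latter is congruent to the unit $X_+'$ modulo $(b,\ep)$.
So we never divide by $a$. Since $e$ is divisible by $\ep^2$, the coefficient of
$\ep^n$ in $\dot\sigma$ depends only on lower coefficients of $\sigma$. By
induction on $n$, if $\sigma$ has no pole in $a$ at time zero, then it has none
at any time.
\end{proof}

\subsection{Transitivity}

\begin{mainlemma}
The extended potentials which satisfy the 3-spin equations form the single
orbit $F_0\cdot G_\fq$.
\end{mainlemma}

\begin{proof}
The orbit consists of solutions by Lemmas~\ref{l:g0} and~\ref{l:same} and
Theorem~\ref{t:inv}. Conversely, let $F=F_0+\ep^m\Theta+O(\ep^{m+1})$ be a
solution. We show that $\Theta=\hat H(F_0)$ for some $H\in\fq_{m-1}$. Then
$F\cdot\exp(-\ep^mH)$ is a solution which agrees with $F_0$ to one more order,
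and induction finishes the proof.

At $b=0$ the glued form is $X_+dW+\ep^m\pi+O(\ep^{m+1})$. Here $\pi$ has zero
regular part, and its polar parts are the two values of $\nabla\Theta$. By
hypothesis $\pi\in\EE\,dw$.

Let $\Theta^\pm$ be the values of $\Theta|_{q_1=0}$, as in Section~\ref{s:3}. We
differentiate them in $s=-3a^2$, keeping $u$ and the series $X_+(w)$ fixed. Let
$\delta$ denote this derivative, taken at a fixed value of the local coordinate
$t$. The critical value $u_\pm$ satisfies $\delta u_\pm=w+W'\delta w$. Up to a
constant, the primitive $S=\int X_+dW$ therefore satisfies
\[
 \delta S=\int X_+\,dw+X_+W'\delta w=X_+\,\delta u_\pm-\int w\,dX_+.
\]
It follows that
\[
 \delta\Theta^\pm
 =\Big(\frac{\p\Theta}{\p u}+\Res X_+\nabla\Theta\Big)\delta u_\pm
 -\Res_{w=\pm a}\Big(\int_0^w w\,dX_+\Big)\pi.
\]
The first term vanishes by the linearization of \eqref{e:string}. For any form
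in $\EE\,dw$, the sum of the residues at $\pm a$ lies in $R$. So the derivative
in $s$ of the Laurent series $\Theta^++\Theta^-$ has no pole, and hence neither
has the series itself.

By Lemma~\ref{l:res}(a), $\Theta|_{q_1=0}=\Res H$ for some $H\in\fq$. By
homogeneity we may take $H$ of order $m-1$. Lemma~\ref{l:stab}(a) then gives
$\Theta=\hat H(F_0)$.
\end{proof}

\subsection{Proof of the Main Theorem}

For $Q\in G_\fq$, the following conditions are equivalent.
\begin{enumerate}
\item[(I)] $F_0\cdot Q$ is a potential.
\item[(II)] $\Res Q(\int h)=0$ for all $h$.
\item[(III)] $h\mapsto Q(\int h)$ is an integrable deformation.
\end{enumerate}
Conditions (I) and (II) are equivalent by \eqref{e:conj} and
Lemma~\ref{l:stab}(a),(c). Conditions (II) and (III) are equivalent by
Lemma~\ref{l:res}, since the elements $Q(\int h)$ always commute in
$\fq[[\ep]]$.

Given an integrable deformation, choose $Q$ by Lemma~\ref{l:qt} and assign to it
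the potential $F_0\cdot Q$. This potential satisfies the 3-spin equations by the
Main Lemma.

The ambiguity in $Q$ is a factor $\exp(\ep^2Z)$ with $E(Z)=0$. By
\eqref{e:grad}, the series $\hat Z(F)$ does not depend on $q$. By the string
equation it does not depend on $u$, and by homogeneity it does not depend on
$\ep$. So this factor adds a constant multiple of $\ep^2$ to the potential.
Every constant occurs, because $Z=\int v_2v_1^{-1}dx$ has $E(Z)=0$ and
$\Res Z=1$.

By Lemma~\ref{l:stab}(b), $F_0\cdot Q=F_0\cdot Q'$ exactly when
$Q'\in G_\fp Q$. The assignment is therefore well defined and injective on
equivalence classes. It is surjective by the Main Lemma and the implication from
(I) to (III).

Finally, a potential is even in $\ep$. The induction in the Main Lemma then uses
only even $m$, so it produces an even $Q$ and an even deformation. \qed

\section{The deformation complex and higher spin} \label{s:6}

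\subsection{The complex}

In this section the coefficients are constant. We replace $\OO$ by $\cc$ in $P$
and in the $M_r$. Section~\ref{s:3} applies without change.

A $j$-cochain is an alternating polydifferential expression in
$h_1''',\dots,h_j'''$, taken modulo total derivatives. With odd variables
$\theta_i=h^{(i+2)}(v)$, $i\ge1$, the cochains form
$\Lambda=P[\theta]/\p P[\theta]$. The flow of $\int h$ is the sum of $h''(v)\p$
and the derivation $\bd$ defined by $\bd\theta_i=0$ and
\[
 \bd v_k=\sum_{i\ge1}\theta_i\,\frac{d^k}{dx^k}\bigg|_{x=0}
 \frac{(v(x)-v(0))^i\,v'(x)}{i!}.
\]
Modulo total derivatives, $h''\p$ acts as $-v_1\theta_1$. So the
Chevalley--Eilenberg differential is $\bd'=\bd-v_1\theta_1$. It satisfies
$\bd'\p=\p\bd$. The group $H^1(\Lambda)$ classifies first order deformations,
and $H^2(\Lambda)$ contains the obstructions.

Give $v_k$ weight $1$ and $\theta_i$ weight $-i$. Let $\Lambda_{g,d}$ be the
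subcomplex whose $j$-cochains have order $2g-1+j$ and weight $g-1-d$.

\subsection{Proof of Theorem~\ref{t:lin}}

Let $\mathcal K(M)$ be the part of bidegree $(g,d)$ in the cone of
$\p:(M[\theta],\bd)\to(M[\theta],\bd')$. Since $\p$ is injective on elements of
$P[\theta]$ of positive order, $\mathcal K(P)$ is quasi-isomorphic to
$\Lambda_{g,d}$. We compute the cohomology of each $\mathcal K(M_r)$.

The coefficient of $\theta_i$ in $\bd$ changes the inverse function $x(v)$ by
$-(v-v(0))^i/i!$. For $r=1$ this means that $\bd=-\sum\theta_i\,\p/\p X_i$.
Multiplication by $X_1$ turns $\bd'$ into $\bd$. So the source and the target of
$\p$ are both the de Rham complex of $\cc[X_1^{\pm1},X_2,\dots]$. Its cohomology
is spanned by $1$ and $\theta_1/X_1$, which occur only for $g=1$. Hence
$\mathcal K(M_1)$ is acyclic.

For $r\ge2$ use the coordinates of Lemma~\ref{l:nf}. The derivation $\bd$ fixes
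$W$ and $w_0$, and changes $dX$ by
\[
 -\sum_i\theta_i\,\frac{d(W-W(w_0))^i}{i!}=-\sum_i\eta_i\,\omega_{ri-1},
\]
with $\eta_i$ as in \eqref{e:eta}. Thus $\bd=-\sum\eta_i\,\p/\p p_{ri-1}$. We
also have $\bd X'(w_0)=-v_1\theta_1X'(w_0)$. So multiplying the target by
$X'(w_0)$ turns $\bd'$ into $\bd$, and turns $\p$ into $\p/\p w_0$ at fixed
$\eta$.

The Poincar\'e lemma removes the variables $p_{ri-1}$ and $\eta_i$, and the
residue \eqref{e:res} removes $w_0$. The cohomology of $\mathcal K(M_r)$ is
therefore a single space $C^{r-1}$ in degree zero. Its basis consists of the
monomials
\[
 p_0^{\,n}\prod_l p_{\mu_l}\cdot\frac1{s_2\cdots s_{r-1}}\prod_l\frac1{s_{\nu_l}}
\]
of order $2g-2$ and weight $g-1-d$, with $\mu$ and $\nu$ as in the theorem. Here
$p_j$ has order $-1$ and weight $-(j+1)/r$, while $s_k$ has order $0$ and weight
$k/r$. Invariance under $\zz/r$ holds because the weight is an integer. The
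order determines $n$, and the condition on the weight is then \eqref{e:size}.

Apply $\mathcal K$ to \eqref{e:cousin}. The double complex has finitely many
terms in each total degree, and its spectral sequence has only one nonzero row.
This gives $H^j(\Lambda_{g,d})=H^j(C)$.

It remains to identify the first differential. By the proof of
Lemma~\ref{l:res}, it sends $\Theta$ to the polar part of $\Theta^++\Theta^-$,
up to sign. For $r=2$, the series $\phi(z)=(dX)^\wedge$ is a constant multiple
of $\sum p_{2i}z^i$. For a power series $\phi$ with $\log\phi=\sum c_iz^i$,
write $\{\log\phi\}=\sum c_i\kappa_i$, where $\kappa_0=2g-2$. The elements of
$C^1$ are then the functions
\[
 \Theta_\ell(\phi)=\ell\big([\exp(-\{\log\phi\})]_d\big),
 \qquad\ell\in\cc[\kappa_1,\kappa_2,\dots]_d^*.
\]
For $r=3$ we may set $p_0=1$. At the critical point $a$ we have
\[
 \phi=(6a)^{-1/2}\Big(A(T)\sum_ip_{3i}z^i-aB(T)\sum_ip_{3i+1}z^i\Big).
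\]
Since $z=1728a^3T$, this is $(6a)^{-1/2}\Psi(T,\tilde p)$, where $\tilde p_j$ is a
nonzero constant times $a^jp_j$ and
\[
 \Psi(T,\tilde p)=(1+T\tilde p_3+T^2\tilde p_6+\cdots)A(T)
 +(\tilde p_1+T\tilde p_4+\cdots)B(T).
\]
Let $\mathsf{FZ}_\mu$ be the coefficient of $\tilde p^{\,\mu}$ in the degree $d$
part of $\exp(-\{\log\Psi\})$, formed with $T$ in place of $z$. Then
\[
 \Theta_\ell^+=\sum_\mu c_\mu\,a^{g-1-3d+|\mu|}\,\ell(\mathsf{FZ}_\mu)\,p^\mu,
 \qquad c_\mu\ne0,
\]
and $\Theta_\ell^-$ is obtained by changing the sign of $a$. The polar part of
the sum consists of the terms with
\[
 g-1+|\mu|<3d,\qquad g\equiv d+|\mu|+1\pmod2.
\]
The $\mathsf{FZ}_\mu$ subject to these conditions are exactly the Faber--Zagier
relations \cite[Theorem~1]{PP}. \qed

\subsection{Consequences}

The next statement shows that the deformations without KdV term have very many
moduli.

\begin{corollary*}
For integers $d\ge0$ and $g\ge3d+9$, the dimension of $H^1(\Lambda_{g,d})$ is the
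number of partitions of $d$. All these first order deformations are
simultaneously unobstructed.
\end{corollary*}

\begin{proof}
If $3d\le g$, then $C^2=0$ by \eqref{e:size}. So $H^1=C^1$ and $H^2=0$. The
Poisson bracket adds orders and weights, with shifts $+1$ and $-2$. It therefore
maps $\Lambda_{g,d}\times\Lambda_{g',d'}$ to $\Lambda_{g+g',d+d'+3}$, and
preserves the condition $g\ge3(d+3)$. Every obstruction lies in a group which
vanishes.
\end{proof}

\begin{remark*}
We close with a conjecture, for which we have only numerical evidence. For
$3d\le2g+5$, we expect $H^j(\Lambda_{g,d})$ to be dual to the weight $2d$ part of
$H^{2d+1-j}(\mathcal M_g)$. In genus $4$, the numbers
$\sum_r(-1)^r\dim C^{r-1}$ for $d=0,\dots,4$ are $1,1,1,-1,0$. This agrees with
Tommasi's computation \cite{To}, including her class in $H^5(\mathcal M_4)$. In
genus $6$ the numbers for $d=0,\dots,5$ are $1,1,2,1,0,-1$. These are the leading
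coefficients of the point count of $\mathcal M_6$ recorded in \cite{HKL}.
\end{remark*}

\begin{thebibliography}{DOSS}

\bibitem[Bu]{Bu} A.~Buryak, \emph{Double ramification cycles and integrable
hierarchies}, arXiv:1403.1719.

\bibitem[BR]{BR} A.~Buryak, P.~Rossi, \emph{Deformations of the Riemann
hierarchy and the geometry of $\mbar_{g,n}$}, arXiv:2504.02079.

\bibitem[Du]{Du} B.~Dubrovin, \emph{On Hamiltonian perturbations of hyperbolic
systems of conservation laws, II}, Comm. Math. Phys. 267 (2006).

\bibitem[DLYZ]{DLYZ} B.~Dubrovin, S.-Q.~Liu, D.~Yang, Y.~Zhang, \emph{Hodge
integrals and tau-symmetric integrable hierarchies of Hamiltonian evolutionary
PDEs}, arXiv:1409.4616.

\bibitem[DOSS]{DOSS} P.~Dunin-Barkowski, N.~Orantin, S.~Shadrin, L.~Spitz,
\emph{Identification of the Givental formula with the spectral curve topological
recursion procedure}, Comm. Math. Phys. 328 (2014).

\bibitem[FSZ]{FSZ} C.~Faber, S.~Shadrin, D.~Zvonkine, \emph{Tautological
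relations and the $r$-spin Witten conjecture}, arXiv:math/0612510.

\bibitem[Gi]{Gi} A.~Givental, \emph{Symplectic geometry of Frobenius
structures}, in Frobenius manifolds, Vieweg, 2004.

\bibitem[HKL]{HKL} Y.~Huang, K.~Kedlaya, J.~B.~Lau, \emph{A census of genus 6
curves over $\mathbb F_2$}, arXiv:2402.00716.

\bibitem[Ja]{Ja} F.~Janda, \emph{Frobenius manifolds near the discriminant and
relations in the tautological ring}, Lett. Math. Phys. 108 (2018).

\bibitem[Lee]{Lee} Y.-P.~Lee, \emph{Witten's conjecture, Virasoro conjecture,
and invariance of tautological equations}, arXiv preprint, November 2003.

\bibitem[LZ]{LZ} S.-Q.~Liu, Y.~Zhang, \emph{On quasi-triviality and
integrability of a class of scalar evolutionary PDEs}, J. Geom. Phys. 57 (2006).

\bibitem[LW]{LW} X.~Liu, C.~Wang, \emph{An AI-generated proof of Virasoro
conjecture for Gromov--Witten invariants}, arXiv:2612.22837.

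\bibitem[Mi]{Mi} T.~Milanov, \emph{Analyticity of the total ancestor potential
in singularity theory}, Adv. Math. 255 (2014).

\bibitem[PP]{PP} R.~Pandharipande, A.~Pixton, \emph{Relations in the
tautological ring of the moduli space of curves}, arXiv:1301.4561.

\bibitem[PPZ]{PPZ} R.~Pandharipande, A.~Pixton, D.~Zvonkine, \emph{Relations on
$\mbar_{g,n}$ via 3-spin structures}, arXiv:1303.1043.

\bibitem[Pi]{Pi} A.~Pixton, \emph{The tautological ring of $\mathcal M_{25}$ is
not Gorenstein}, arXiv:2609.15949.

\bibitem[Te]{Te} C.~Teleman, \emph{The structure of 2D semi-simple field
theories}, Invent. Math. 188 (2012).

\bibitem[To]{To} O.~Tommasi, \emph{Rational cohomology of the moduli space of
genus 4 curves}, Compos. Math. 141 (2005).

\bibitem[YZ]{YZ} D.~Yang, D.~Zagier, \emph{Mapping partition functions}, arXiv
preprint, 2023.

\end{thebibliography}

\end{document}
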